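\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathbb O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\la}{\lambda}
\newcommand{\Cb}{\overline{C}}
\newcommand{\Pt}{\mathscr P^\tau_n}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Dim}{\operatorname{Dim}_t}
\DeclareMathOperator{\Hom}{Hom}
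\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SStd}{SStd}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\eu}{eu}

\begin{document}

\title[Graded decomposition numbers over an arbitrary field]{The graded decomposition numbers of diagrammatic Cherednik algebras over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express all graded decomposition numbers of all diagrammatic Cherednik algebras, over any field, as anti-spherical $p$-Kazhdan--Lusztig polynomials of affine type $A$. This follows from an isomorphism with an endomorphism algebra of parity sheaves, from which we also deduce level--rank duality in odd characteristic.
\end{abstract}

\maketitle

\section*{Introduction}

Webster \cite{Web} attaches a graded quasi-hereditary algebra $A(n,\theta,\kappa)$ to each weighting $\theta\in\RR^l$ and multicharge $\kappa\in(\ZZ/e\ZZ)^l$. Over $\CC$ its modules form a graded version of category $\mathcal O$ for a rational Cherednik algebra of type $G(l,1,n)$. The algebra is defined over any field $\Bbbk$, of characteristic $p\geq0$ say, and the basic problem is to find its graded decomposition numbers $d_{\la\mu}(t)$.

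Bowman, Cox and Speyer \cite{BCS} showed that $d_{\la\mu}(t)$ is a Kazhdan--Lusztig polynomial of type $\hat A_{l-1}$ under five hypotheses: $\Bbbk=\CC$, the weighting is FLOTW, no two entries of $\kappa$ are equal or adjacent, the block is $e$-regular, and each component of $\la$ and $\mu$ has at most one column. Over $\CC$ the whole matrix is known by \cite{RSVV,Los,Web}, in terms of Uglov's canonical bases \cite{Ugl}. Bowman and Cox \cite{BC} extended the path combinatorics of \cite{BCS} to several columns and to arbitrary fields.

In positive characteristic there are two main results, both extending the work of Riche and Williamson \cite{RW} on $GL_n$. Elias and Losev \cite{EL} express the ungraded decomposition numbers of cyclotomic Schur algebras through $p$-Kazhdan--Lusztig polynomials; this is the case of a well-separated weighting, with $e=p$ or $p\nmid e$. Bowman, Cox and Hazi \cite{BCH} obtain graded decomposition numbers of quiver Hecke algebras for regular blocks and FLOTW weightings, when the numbers of columns are bounded by the gaps in the multicharge. In particular, the total number of columns is then less than $e$.

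In this paper we remove all five hypotheses. Theorem \ref{main} states that, for every field, every $e\geq2$, every $\theta$ and $\kappa$, and all multipartitions $\la,\mu$ with the same residues,
\[
d_{\la\mu}(t)={}^pn_{w_\la,w_\mu}(t).
\]
The right-hand side is an anti-spherical $p$-Kazhdan--Lusztig polynomial for a parabolic subgroup $\mathfrak S_{h_1}\times\dots\times\mathfrak S_{h_l}$ of the affine Weyl group of type $\hat A_{N-1}$, where $N=h_1+\dots+h_l$ and $h_m$ bounds the number of columns in the $m$th component. The formula covers those $\mu$ which label no simple module of the Hecke algebra. It is deduced from Theorem \ref{iso}, which identifies the algebra itself with an endomorphism algebra of parity sheaves on partial affine flag varieties.

The argument of \cite{BCS} depends on Koszulity, which fails in characteristic $p$. We show that Koszul \emph{duality} survives. In odd characteristic, Theorem \ref{duality} gives a derived equivalence which exchanges the level $l$ with the quantum characteristic $e$ and preserves standard modules. Over $\CC$ this is, up to Ringel duality, the level--rank duality conjectured by Chuang and Miyachi and proved in \cite{SVV,RSVV,Web}.

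The proof treats the columns of a multipartition as $N$ particles on a line, and a loading as a timetable for them. Timetables give Bott--Samelson varieties. We add to each loading a fixed staircase of points; the histories in which two columns of one component never meet are then exactly the semistandard tableaux. The main work is to show that a strand passes through the staircase at no cost, and that the diagrammatic and geometric lattices agree integrally. Several ingredients are borrowed. The link between cyclic quivers and affine flags is Lusztig's \cite{Lus}, and the geometric meaning of crossings is as in \cite{VV,Web2}. Seminormal forms for quiver Hecke algebras appear in \cite{HM}, and non-intersecting paths in \cite{GV}. Proposition \ref{key} is a singular, geometric analogue of the anti-spherical light leaves basis of \cite{LW}.

Here is a small example of the combinatorics. Take $e=3$, $n=3$, $\kappa=(0,0)$ and $\theta=(0,-1/2)$, with ghost distance $1$. Allow two columns in the first component and one in the second, so that $N=3$. Particle $1$ is the column of the second component, particles $2$ and $3$ are those of the first, and the parabolic subgroup is $\langle s_2\rangle$. For the empty bipartition the particles sit at $(0,0,1)$, and each node lowers its particle by one. Thus
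\[
\alpha=((2,1),\emptyset),\qquad \beta=(\emptyset,(1^3)),\qquad \gamma=((1^3),\emptyset)
\]
correspond to $(0,-2,0)$, $(-3,0,1)$ and $(0,-3,1)$. These lie in the orbit of the singular point $(-2,0,0)$, and the longest elements carrying that point to them are $w_\alpha=s_1s_2$, $w_\beta=s_0s_2$ and $w_\gamma=s_1s_0s_2$. Hence $d_{\alpha\gamma}(t)=d_{\beta\gamma}(t)=t$ and $d_{\alpha\beta}(t)=0$ over every field.

\section{Paths and parity sheaves}

Throughout, $\Bbbk$ is a field of characteristic $p\geq0$. We put $\OO=\ZZ_p$ if $p>0$ and $\OO=\mathbb Q$ if $p=0$. In this section we fix integers $N\geq1$ and $e\geq2$.

\subsection{The alcove geometry}

A \emph{point} is a sequence $x=(x_a)_{a\in\ZZ}$ of real numbers with $x_{a+N}=x_a+e$. We call $x_a$ the \emph{position of particle $a$}; particles $a$ and $a+N$ always move together. The affine Weyl group $W=\langle s_0,\dots,s_{N-1}\rangle$ acts by permuting the particles, with $s_a$ exchanging $a+jN$ and $a+1+jN$ for all $j$. (It is trivial if $N=1$.)

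The orbit of $x$ contains a unique weakly increasing point $x^+$, whose stabiliser is a finite standard parabolic subgroup $W_K$. We give the orbit the Bruhat order of $W/W_K$; thus $s_ax>x$ if and only if $x_a<x_{a+1}$. Let $w_x$ be the \emph{longest} element carrying $x^+$ to $x$. The shortest such element has length
\[
\ell(x)=|\{(a,b)\mid 1\leq a\leq N,\ a<b,\ x_a>x_b\}|.
\]

Fix a partition of $\{1,\dots,N\}$ into intervals. We call these intervals, and their translates by multiples of $N$, \emph{families}. Let $J$ be the set of $s_a$ such that $a$ and $a+1$ lie in one family. A point is \emph{dominant} if it is strictly increasing on each family. It has a \emph{collision} if two particles of one family have the same position.

\subsection{Parity sheaves}

Let $v_1,\dots,v_N$ be the standard basis of $\CC((\varpi))^N$ and put $v_{a+N}=\varpi v_a$. A point $x$ determines the chain of lattices $\langle v_a\mid x_a\geq q\rangle$, $q\in\RR$. The orbit of this chain under $SL_N(\CC((\varpi)))$ is the partial affine flag variety $\Fl_K$. We use a separate copy of $\Fl_K$ for each $W$-orbit of points. Let $I$ be the Iwahori subgroup fixing the chain of a strictly increasing point, and let $P_s\supset I$ be the minimal parahoric subgroups. The $I$-orbit $O_x$ of the chain of $x$ is an affine space of dimension $\ell(x)$, and we write $j_x$ for its inclusion.

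Let $T=(\CC^\times)^{N+1}$ act so that $v_a$ has weight $\chi_a$, where $\chi_{a+N}=\chi_a-e\hbar$. Put
\[
R=H^\bullet_T(\mathrm{pt};\OO)=\OO[\chi_1,\dots,\chi_N,\hbar],\qquad S=R/(\chi_a-\chi_{a+1}\mid s_a\in J).
\]
Then $S$ is a domain, and $\chi_a=\chi_b$ in $S$ if and only if $a$ and $b$ lie in the same family. We make $\Bbbk$ into an $S$-algebra by sending the variables to zero.

Let $\cP$ be the category of $T$-equivariant parity complexes over $\OO$ for the stratification by $I$-orbits. Let $\cE_y$ be the self-dual indecomposable object with support $\overline{O_y}$, and define
\[
C_y(\cE)=\Hom^\bullet(\underline{\OO}_{O_y}[\ell(y)],\,j_y^!\cE).
\]
We use the following standard facts; see \cite[Sections 2 and 4.1]{JMW} and \cite[Section 2]{MR}.
\begin{itemize}
\item[(P1)] The graded morphism spaces of $\cP$ are free over $R$. Applying $-\otimes_R\Bbbk$ gives those between the corresponding non-equivariant parity complexes over $\Bbbk$, and $\cE_y$ stays indecomposable.
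\item[(P2)] Restriction to an open union of orbits is surjective on morphisms. The filtration of $\Hom^\bullet(\cE,\cE')$ by support has subquotients $\Hom^\bullet(j_y^*\cE,j_y^!\cE')$.
\item[(P3)] If $sy\leq y$ for a simple reflection $s$, then $\cE_y$ is $P_s$-equivariant.
\end{itemize}
We need the usual ``double leaves'' consequence of (P2). For each $y$ choose a self-dual $\cR_y\in\cP$ which is supported on $\overline{O_y}$ and restricts to $\underline\OO[\ell(y)]$ on $O_y$. Write $\mathbb D$ for Verdier duality.
\begin{itemize}
\item[(P4)] The map $\Hom^\bullet(\cR_y,\cE)\to C_y(\cE)$ is onto. Let $\cE,\cE'$ be self-dual, and for each $y$ let $\beta$ and $\beta'$ run over lifts of bases of $C_y(\cE)\otimes_RS$ and $C_y(\cE')\otimes_RS$. Then the composites $\beta'\circ\mathbb D\beta$ form a basis of $\Hom^\bullet(\cE,\cE')\otimes_RS$.
\end{itemize}

\begin{defn}
A morphism is \emph{negligible} if it factors through a sum of shifts of objects $\cE_z$ with $z$ not dominant. The category $\cP_J$ is obtained from $\cP$ by killing the negligible morphisms and applying $-\otimes_RS$. We put $\cP_{J,\Bbbk}=\cP_J\otimes_S\Bbbk$.
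\end{defn}

For $y$ dominant, let $\Cb_y(\cE)$ be the image of the natural map
\[
C_y(\cE)\otimes_RS\longrightarrow H^{\bullet-\ell(y)}_T(O_y,j_y^*\cE)\otimes_RS.
\]

\begin{lem}\label{descend}
Let $y$ be dominant. Then $\Cb_y(\cE_y)\cong S$, and $\Cb_y(\cE_z)=0$ if $z$ is not dominant. Hence $\Cb_y$ is a functor on $\cP_J$.
\end{lem}

\begin{proof}
The first claim is clear. For the second choose $s=s_a\in J$ with $sz\leq z$. The set $O=O_y\cup O_{sy}$ is a $P_s$-orbit, in which $O_y$ is a smooth divisor with normal weight $\pm(\chi_a-\chi_{a+1})$. By (P3), the $!$-restriction of $\cE_z$ to $O$ is a sum of shifted constant sheaves. The map defining $\Cb_y(\cE_z)$ factors through the corresponding map for this restriction. The latter is multiplication by the normal weight, which is zero in $S$.
\end{proof}

The $p$-Kazhdan--Lusztig polynomials ${}^ph_{v,w}=\sum_i\dim H^{-\ell(v)-i}((\cE_w\otimes\Bbbk)_v)\,t^i$ are defined on the full affine flag variety. For $v,w$ minimal in $W_Jv$, $W_Jw$, their anti-spherical versions are
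\[
{}^pn_{v,w}=\sum_{u\in W_J}(-t)^{\ell(u)}\,{}^ph_{uv,w}.
\]
For $p=0$ these are the ordinary polynomials $h_{v,w}$ and $n_{v,w}$.

Let $\mathsf N$ be the $\ZZ[t^{\pm1}]$-module with a generator $[x]$ for each point and relations
\begin{equation}\label{rels}
[sx]+t[x]=0\quad(s\in J,\ sx>x),\qquad [x]=0\quad(s\in J,\ sx=x).
\end{equation}
The dominant points form a basis, and $[x]=0$ if $x$ has a collision. Define
\[
\ch\cE=\sum_{x,i}\dim H^{-\ell(x)-i}((\cE\otimes\Bbbk)_x)\,t^i\,[x]\in\mathsf N.
\]
By (P3), $\ch\cE_z=0$ unless $z$ is dominant. The pull-back of $\cE_y$ to the full flag variety is a shift of $\cE_{w_y}$ (see \cite[Appendix A]{ACR}), and $w_{ux}=uw_x$ for $u\in W_J$ and $x$ dominant. Hence for dominant $y$
\begin{equation}\label{chE}
\ch\cE_y=\sum_{x\in Wy\text{ dominant}}{}^pn_{w_x,w_y}\,[x].
\end{equation}

\subsection{Paths in the geometry}

Fix a starting time $\tau\in\RR$ and a strictly increasing starting point $\xi$, such that $\xi_1,\dots,\xi_N$ are distinct and non-zero modulo $\ZZ$. A \emph{timetable} $\bj$ is a finite set of pairs $(\sigma,i)$ with $\sigma>\tau$ and $i\in\ZZ/e\ZZ$. The particles move as follows. A particle which is not at an integer moves down at unit speed until it \emph{arrives} at one, and there it waits. For each $(\sigma,i)\in\bj$, one of the particles waiting at position $i$ \emph{departs} downwards at time $\sigma$, together with its translates.

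Arrivals and departures are called \emph{events}, and we always assume that they occur at distinct times. A \emph{path} $\omega$ for $\bj$ is a choice of departing particles. We record it as a sequence of points $\omega(0),\omega(1),\dots$, taken at fixed times separating the events. The $W$-orbit of $\omega(k)$ does not depend on $\omega$. A path is \emph{collision-free} if no $\omega(k)$ has a collision. Particles can only overtake by meeting, so this holds if and only if every $\omega(k)$ is dominant.

At an event of $\omega$ in which particle $a$ arrives or departs, call a particle $b$ \emph{higher} if $b>a$ and $b$ is waiting at the same position. Let $d^+(\omega)$ and $d^-(\omega)$ be the total numbers of higher particles at departures and at arrivals, respectively. Define
\[
\deg\omega=d^+(\omega)-d^-(\omega),\qquad \eu(\omega)=\prod_{\text{departures}}\ \prod_{b\text{ higher}}(\chi_a-\chi_b).
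\]

Let $X(\bj)$ be the variety of sequences of lattice chains $L(0),L(1),\dots$, with $L(k)$ in the flag variety of $\omega(k)$, subject to the following conditions. The chain $L(0)$ is that of $\xi$. An arrival forgets the lattice separating the arriving particle from its destination. A departure inserts a new lattice, namely a hyperplane in the subquotient belonging to the position concerned. If there is no path we put $X(\bj)=\emptyset$.

Thus $X(\bj)$ is an iterated projective bundle with an action of $I$ and $T$, and its $T$-fixed points are the paths. The $k$th departure, from an integer position $i$, has a tautological quotient line bundle $\mathcal L_k$. The classes $Y_k=c_1(\mathcal L_k)+i\hbar$ generate $H_T^\bullet(X(\bj))$ over $R$. If particle $a$ makes this departure in $\omega$, then $Y_k(\omega)=\chi_a+i\hbar$. Let $\pi$ send a sequence to its last chain, and put
\[
\cF(\bj)=\pi_*\underline\OO_{X(\bj)}[\dim X(\bj)].
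\]

Let $X_\omega$ be the set of sequences with $L(k)\in O_{\omega(k)}$ for all $k$. The maps between consecutive orbits are bundles of affine spaces, so the $X_\omega$ pave $X(\bj)$, and also pave the fibres of $\pi$. When $a$ departs, the projective space of choices has tangent weights $\chi_a-\chi_b$, where $b$ runs over the particles left behind; those with $b<a$ are tangent to the $I$-orbit. When $a$ arrives, the length drops by the number of higher particles. Consequently $X_\omega$ has codimension $d^+(\omega)$, its normal weights at $\omega$ have product $\eu(\omega)$, and it maps onto its final orbit with fibres of dimension $d^-(\omega)$. In particular $\cF(\bj)$ is a self-dual parity complex.

\begin{lem}\label{char}
We have $\ch\cF(\bj)=\sum_\omega t^{\deg\omega}\,[\text{endpoint of }\omega]$, where the sum is over the collision-free paths for $\bj$.
\end{lem}

\begin{proof}
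By the paving, the formula holds with the sum over all paths. That sum is obtained from $[\xi]$ by applying one linear operator for each event. We claim that these operators preserve the relations \eqref{rels}. Let $s=s_a\in J$. The operators commute with $s$, with equal powers of $t$, except when $a$ and $a+1$ meet or separate. If they meet, the first relation is sent to a multiple of the second. If they separate, the terms in which $a+1$ and $a$ depart have exponents $j$ and $j+1$ for some $j$, and so form a multiple of the first relation. This proves the claim. We may therefore discard the points with a collision after each event.
\end{proof}

\subsection{Collision-free paths}

Let $b_\omega$ be the class of $\overline{X_\omega}$. The module $C_y(\cF(\bj))$ is the equivariant Borel--Moore homology of $\pi^{-1}(O_y)$. It has a basis given by the $b_\omega$ with $\omega$ ending at $y$, and $b_\omega$ has degree $\deg\omega$. Restricting cohomology classes to fixed points, we regard elements of $C_y(\cF(\bj))$ and $\Cb_y(\cF(\bj))$ as functions on the paths ending at $y$.

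Write $\omega'\prec\omega$ if $\omega'(k)<\omega(k)$ at the last $k$ for which these points differ. This is a partial order. We have $b_\omega(\omega)=\eu(\omega)$, and $b_\omega(\omega')=0$ unless $\omega'\preceq\omega$.

\begin{prop}\label{key}
Let $y$ be dominant and $\cF=\cF(\bj)$.
\begin{itemize}
\item[$(i)$] Every element of $\Cb_y(\cF)$ vanishes on the paths with a collision, and is determined by its values on the collision-free paths.
\item[$(ii)$] The $b_\omega$, for collision-free $\omega$ ending at $y$, form an $S$-basis of $\Cb_y(\cF)$.
\item[$(iii)$] The kernel of $C_y(\cF)\otimes_RS\to\Cb_y(\cF)$ has a basis each of whose elements lifts to a negligible morphism $\cR_y\to\cF$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\omega$ be a path to $y$ whose last collision is at $\omega(k_0)$. The later points are dominant, because $y$ is. Hence the next event is the departure of some particle $a$ which leaves $a+1$ behind, where $s=s_a\in J$. Define a path $\hat\omega$ to $sy$ by $\hat\omega(k)=\omega(k)$ for $k\leq k_0$ and $\hat\omega(k)=s\omega(k)$ for $k>k_0$. Put $\alpha=\chi_a-\chi_{a+1}$.

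Each $Y_k$ takes the same value in $S$ at $\omega$ and at $\hat\omega$, and hence so does every class on $X(\bj)$. If $\omega'$ ends at $y$ then $b_{\omega'}(\hat\omega)=0$, since $sy>y$. So $b_{\omega'}(\omega)=0$ in $S$, which proves the first half of $(i)$.

The union $X_\omega\cup X_{\hat\omega}$ consists of the sequences with $L(k)\in O_{\omega(k)}$ for $k\leq k_0$ and $L(k)\in P_sO_{\omega(k)}$ for $k>k_0$. As $O_{\omega(k_0)}$ is itself a $P_s$-orbit, this is an iterated fibre bundle with smooth fibres. It contains $X_\omega$ as a divisor with normal weight $\pm\alpha$. Therefore
\begin{equation}\label{divisor}
\alpha\,b_{\hat\omega}(\omega)=\pm\eu(\omega).
\end{equation}

We claim that if $\omega'$ ends at $y$ and $b_{\hat\omega}(\omega')\neq0$, then $\omega'\preceq\omega$. We have $\omega'(k)\leq\hat\omega(k)$ for all $k$. Let $k$ be last with $\omega'(k)\neq\omega(k)$. There is nothing to prove if $k\leq k_0$. Otherwise $\omega'(k+1)=\omega(k+1)$ is dominant. The intervening event is an arrival, since the point before a departure is determined by the point after it. So $\omega'(k)$ is dominant too. Now $\omega'(k)\leq s\omega(k)$ and $s\omega'(k)>\omega'(k)$, and the lifting property of the Bruhat order gives $\omega'(k)<\omega(k)$. This proves the claim.

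Let $O=O_y\cup O_{sy}$. The cycle $\overline{X_{\hat\omega}}$ defines a morphism from a shift of $\underline\OO_O$ to the $!$-restriction of $\cF$ to $O$. Composing with the Gysin map of the divisor $O_y\subset O$ gives an element $f_\omega\in C_y(\cF)$. Its image in $H_T^\bullet(\pi^{-1}(O_y))$ is $\pm\alpha\,b_{\hat\omega}$, so it is zero in $\Cb_y(\cF)$. By (P3), $\cE_{sy}$ is constant on $O$, and by (P2) our morphism extends to $\cE_{sy}\to\cF$. By (P4), $f_\omega$ therefore lifts to a morphism $\cR_y\to\cE_{sy}\to\cF$, which is negligible.

By \eqref{divisor} and the claim, $f_\omega$ equals $\pm b_\omega$ plus a combination of the $b_{\omega'}$ with $\omega'\prec\omega$. Thus the $f_\omega$, together with the $b_\omega$ for collision-free $\omega$, form a basis of $C_y(\cF)$. The latter elements span $\Cb_y(\cF)$. Their values on collision-free paths form a triangular matrix, whose diagonal entries $\eu(\omega)$ are non-zero in $S$. All the remaining statements follow.
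\end{proof}

\subsection{Changing the timetable}\label{moves}

The variety $X(\bj)$ depends only on the order of the events at each residue. When the times vary continuously, two further things can happen. Each gives morphisms in $\cP$, whose effect on fixed points is given by the localisation formula.

\begin{itemize}
\item[(M1)] \emph{An arrival and a departure at the same residue change order.} Let the departure come first in $\bj$ and second in $\bj'$. Then $X(\bj)$ is the smooth divisor in $X(\bj')$ on which the arriving line lies in the chosen hyperplane. We obtain restriction and Gysin morphisms between $\cF(\bj')$ and $\cF(\bj)$, both of degree $1$. The first restricts functions. The second extends by zero and multiplies by $\chi_a-\chi_b$, where $a$ departs and $b$ arrives.
\item[(M2)] \emph{Two departures from the same residue pass one another}, and so do the resulting arrivals. Forgetting the lattice between the two particles is a $\mathbb P^1$-bundle. Pushing forward and pulling back gives an endomorphism of $\cF(\bj)$ of degree $-2$. Up to a fixed sign it sends $f$ to the function $\omega\mapsto(f(\omega)-f(\omega'))/(\chi_a-\chi_b)$. Here $a$ and then $b$ depart in $\omega$, and $\omega'$ is the path in which they depart in the other order.
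\end{itemize}
Reversing a move replaces its morphism by the Verdier dual, up to sign. In (M2), if $\omega$ is collision-free then so is $\omega'$, and $\chi_a-\chi_b\neq0$ in $S$. By Proposition \ref{key}$(i)$, the same formulas therefore describe the maps induced on $\Cb_y$ in terms of collision-free paths alone.

\section{The diagrammatic Cherednik algebra}

We recall what we need from \cite{Web} and \cite[Section 2]{BCS}, rescaling so that the ghost distance is $g=1$. We take $2\leq e<\infty$. Nothing is lost, since for fixed $n$ the algebra for $e=\infty$ coincides with that for any large enough $e$.

\subsection{Combinatorial preliminaries}

Fix $\kappa\in(\ZZ/e\ZZ)^l$ and a weighting $\theta\in\RR^l$ whose entries are distinct modulo $\ZZ$. The weighting is \emph{FLOTW} if $|\theta_m-\theta_{m'}|<1$ for all $m,m'$. The node $(r,c,m)$ of an $l$-multipartition lies in row $r$ and column $c$ of component $m$, and has residue $\kappa_m+c-r$.

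A \emph{loading} is a set of $n$ real numbers, each labelled by a residue. It is \emph{generic} if no two of them differ by $1$ and none lies in any $\theta_m+\ZZ$. The loading $\bi_\la$ of a multipartition $\la$ of $n$ has a number $\theta_m+r-c+(r+c)\epsilon$ for each node $(r,c,m)$, labelled by its residue, where $\epsilon>0$ is sufficiently small.

A \emph{filling} of $\la$ by a loading $\bi$ is a residue-preserving bijection $\sT$ from the nodes of $\la$ to $\bi$. It is \emph{semistandard} if
\begin{equation}\label{ss}
\sT(1,1,m)>\theta_m,\qquad \sT(r,c,m)>\sT(r-1,c,m)+1,\qquad \sT(r,c,m)>\sT(r,c-1,m)-1
\end{equation}
whenever these nodes exist. We write $\SStd(\la,\bi)$ for the set of semistandard fillings, and $\SStd(\la,\mu)$ when $\bi=\bi_\mu$. If $\SStd(\la,\mu)\neq\emptyset$ then $\la\trianglerighteq\mu$ in the $\theta$-dominance order. This order requires $\bi_\la$ to have at least as many points of each residue as $\bi_\mu$ to the left of each real number.

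\subsection{The algebra and its cellular basis}

A \emph{diagram} is a generic motion of a loading, read from bottom to top, whose strands may carry dots. Each strand has a ghost one unit to its left, and there is a red line at each $\theta_m$. Attach a variable $Y_k$ to each strand, and introduce parameters $\zeta_1,\dots,\zeta_l,\hbar$. Diagrams then act on polynomials by the following rules.
\begin{itemize}
\item[(a)] A dot has degree $2$ and multiplies by the variable of its strand.
\item[(b)] A crossing of two strands of equal residue has degree $-2$ and acts by the divided difference operator in their variables.
\item[(c)] A crossing of an $i$-strand, with variable $Y$, and the ghost of an $(i-1)$-strand, with variable $Y'$, has degree $1$. It multiplies by $Y'-Y+\hbar$ if the ghost ends on the right, and by $1$ otherwise.
\item[(d)] A crossing of a $\kappa_m$-strand and the red line at $\theta_m$ has degree $1$. It multiplies by $Y-\zeta_m$ if the strand ends on the right, and by $1$ otherwise.
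\end{itemize}
All other crossings have degree $0$ and act as the identity.

The algebra $A=A(n,\theta,\kappa)$ is the $\Bbbk$-span of the diagrams between the loadings $\bi_\mu$, modulo two kinds of relation. The \emph{local relations} concern isotopies, dots passing crossings, bigons and triple points. They hold for the above operators when $\zeta_m=\hbar=0$ (see \cite{Web,Web2}), and we fix their signs by this requirement. For general parameters they hold after adding multiples of $\zeta_m$ and $\hbar$ to the bigon relations; we call these the \emph{deformed relations}. Secondly, a diagram is zero if it passes through an \emph{unsteady} loading. This is one in which a non-empty set of strands lies more than one unit to the left of all other strands and all red lines.

For $\sT\in\SStd(\la,\mu)$, let $B_\sT$ be the diagram from $\bi_\la$ to $\bi_\mu$ which moves the point of each node in a straight line to its entry in $\sT$. (If necessary we first perturb $\bi_\mu$ slightly.) Write $*$ for reflection in the horizontal axis, and put $\deg\sT=\deg B_\sT$.

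\begin{thm}[{\cite[Section 2.6]{Web}; see also \cite{Bow}}]\label{cell}
The elements $B_\sS B_\sT^*$, for $\sS\in\SStd(\la,\mu)$ and $\sT\in\SStd(\la,\nu)$, form a graded cellular basis of $A$ for the $\theta$-dominance order, and $A$ is quasi-hereditary.
\end{thm}

Let $\Delta(\la)$ and $L(\la)$ be the graded standard and simple modules, and let $1_\mu$ be the idempotent of $\bi_\mu$. Put $d_{\la\mu}(t)=\sum_k[\Delta(\la):L(\mu)\langle k\rangle]\,t^k$, where $(M\langle k\rangle)_i=M_{i-k}$. Taking the graded dimension of $1_\mu\Delta(\la)$ gives
\begin{equation}\label{dimeq}
\sum_{\sT\in\SStd(\la,\mu)}t^{\deg\sT}=\sum_\nu d_{\la\nu}(t)\,\Dim 1_\mu L(\nu).
\end{equation}
The matrix $(\Dim1_\mu L(\nu))$ is unitriangular.

\subsection{A seminormal form}

The \emph{content} of $(r,c,m)$ is $\zeta_m+(c-r)\hbar$. Given a filling $\sT$, let $Y_k(\sT)$ be the content of the node assigned to the $k$th strand. Let $V_\la(\bi)$ be the space of functions from $\SStd(\la,\bi)$ to the fraction field of $\OO[\zeta_1,\dots,\zeta_l,\hbar]$.

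We let diagrams act on these spaces by rules (a)--(d), reading a function as zero on fillings which are not semistandard. In (b), exchanging the variables means exchanging the two nodes. A matrix entry of a diagram is then a sum over \emph{histories}, that is, sequences of semistandard fillings. In a history each node follows its strand, except that at a crossing of type (b) the two nodes may be exchanged.

\begin{lem}\label{semi}
These operators are well defined and satisfy the deformed relations. If $\bi$ is unsteady then $V_\la(\bi)=0$.
\end{lem}

\begin{proof}
Two nodes of equal content have the form $(r,c,m)$ and $(r+j,c+j,m)$ with $j>0$. In a semistandard filling their strands are separated by the ghost of $(r+1,c,m)$, and their ghosts are separated by the strand of $(r,c+1,m)$. Two strands which cross in a local relation are separated by at most one such obstacle. They therefore carry distinct contents, and no denominator vanishes.

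Fix a local relation and a semistandard filling at its bottom. Consider all fillings obtained by permuting nodes among the strands of equal residue which cross in the relation. They give distinct values of $(Y_1,\dots,Y_n)$, so every function on them is a polynomial. The relation therefore holds if we sum over all histories, semistandard or not.

It remains to see that a history with semistandard ends contributes zero if it violates \eqref{ss} in between. The violated inequality concerns two adjacent nodes, or the node $(1,1,m)$. The strands carrying these nodes then make a crossing of type (c) or (d) in both directions, and in one direction the factor is zero.

Finally, suppose that $\bi$ is unsteady and $\sT\in\SStd(\la,\bi)$. Choose a node with $r+c$ minimal among those whose entries belong to the left-hand set of strands. This node violates one of the inequalities \eqref{ss}, a contradiction.
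\end{proof}

\section{The graded decomposition numbers}

Choose $\tau<\min_m\theta_m$ lying in no $\theta_m+\ZZ$, and set
\[
h_m=\lceil\theta_m-\tau\rceil,\qquad N=h_1+\dots+h_l.
\]
Let $\Pt$ be the set of multipartitions of $n$ with at most $h_m$ columns in component $m$, for all $m$. These are the $\la$ such that $\bi_\la$ lies to the right of $\tau$, so $\Pt$ is closed under going down in the dominance order. Let $A^\tau$ be the quotient of $A$ by the ideal generated by the $1_\nu$ with $\nu\notin\Pt$. It has a cellular basis consisting of the $B_\sS B_\sT^*$ of shapes in $\Pt$, and its decomposition numbers are those of $A$.

For $\tau\ll0$ we have $A^\tau=A$. If $\theta$ is FLOTW and $\tau$ is just below $\min_m\theta_m$, then every $h_m=1$, and $A^\tau$ is the one-column quotient studied in \cite{BCS}.

\subsection{The geometry}

Let $\tilde\kappa_m\in\ZZ$ be the lift of $\kappa_m$ with $0<\tilde\kappa_m+\theta_m-\tau<e$. Number the $N$ columns $(c,m)$, $1\leq c\leq h_m$, from $1$ to $N$, first by increasing $\tilde\kappa_m+\theta_m$ and then by increasing $c$. These are our particles, and the columns of each component form a family. We identify $S$ with $\OO[\zeta_1,\dots,\zeta_l,\hbar]$ by setting $\zeta_m=\chi_{(c,m)}+\tilde\kappa_m\hbar$.

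\begin{defn}
For $\la\in\Pt$, let $x^\la$ be the dominant point given by
\[
x^\la_{(c,m)}=\tilde\kappa_m+c-1-(\text{length of column $c$ of }\la^{(m)}),
\]
and put $w_\la=w_{x^\la}$.
\end{defn}

The $W$-orbit of an integral point is determined by the sum of $x_1,\dots,x_N$ and their multiset of residues. Hence $x^\la$ and $x^\mu$ lie in one orbit if and only if $\la$ and $\mu$ have the same multiset of residues.

Let $\eta>0$ be very small compared with all other data, including the loadings and diagrams under discussion. The \emph{staircase} consists of the nodes $(r,c,m)$ with $r\leq0$, $c\geq1$ and $c-r\leq h_m$. To such a node we assign the time
\[
\theta_m+r-c+(r+c)\eta
\]
and the residue $\kappa_m+c-r$. The top node of each column has $c-r=h_m$, so its time lies in $(\tau-1,\tau)$. We declare that particle $(c,m)$ left position $\tilde\kappa_m+h_m$ at that time. This defines a strictly increasing starting point, with $\xi_{(c,m)}=\tilde\kappa_m+\theta_m-\tau+O(\eta)$. The other nodes of the staircase, and their times, are called \emph{frozen}. For $0\leq d<h_m$ there are exactly $d$ frozen times near $\theta_m-d$.

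For a generic loading $\bi$ to the right of $\tau$, let $\bi^+$ be the timetable consisting of $\bi$ and the frozen times. We put $\cF_\mu=\cF(\bi_\mu^+)$.

\begin{lem}\label{bij}
Every collision-free path for $\bi^+$ ends at $x^\la$ for some $\la\in\Pt$. Those ending at $x^\la$ are in bijection with $\SStd(\la,\bi)$, and this bijection preserves the values in $S$ of the $Y_k$.
\end{lem}

\begin{proof}
Given a path, enter in the node $(r,c,m)$ the time $\sT(r,c,m)$ at which particle $(c,m)$ leaves position $\tilde\kappa_m+c-r$, if it does so. The corresponding $Y_k$ takes the value $\zeta_m+(c-r)\hbar$. A particle must arrive before it departs, which is the second inequality of \eqref{ss}. The path is collision-free if and only if, for $c>1$, particle $(c-1,m)$ leaves each position before $(c,m)$ arrives there. This says that if $(r,c,m)$ is filled then so is $(r,c-1,m)$, and that the third inequality holds.

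A frozen node $(r,c,m)$ lies below the top node of its column, and to the left of the top node $(r,r+h_m,m)$. In a collision-free path it is therefore filled, with an entry within $O(\eta)$ of $\theta_m+r-c$. This entry must be a frozen time. Since entries increase along diagonals, each frozen node receives its own time.

The nodes with $r\geq1$ then form a multipartition in $\Pt$, filled by $\bi$. The remaining conditions are $\sT(1,c,m)>\theta_m-c+1$. For $c=1$ this is the first inequality of \eqref{ss}, and for $c>1$ it follows from \eqref{ss}.
\end{proof}

For $\sT\in\SStd(\la,\bi)$ define
\[
\Gamma(\sT)=\prod\big(Y_k(\sT)-\zeta_m-d\hbar\big),
\]
where the product is over all $k$, $m$ and $1\leq d<h_m$ such that the $k$th point of $\bi$ has residue $\kappa_m+d$ and lies to the left of $\theta_m-d$. By \eqref{ss}, a node of content $\zeta_m+d\hbar$ has entry greater than $\theta_m-d$. Hence $\Gamma(\sT)\neq0$. By Proposition \ref{key} and Lemma \ref{bij}, the map
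\begin{equation}\label{embed}
\Cb_{x^\la}(\cF(\bi^+))\longrightarrow V_\la(\bi),\qquad f\longmapsto\Gamma f,
\end{equation}
embeds its source as an $S$-lattice of full rank.

\begin{prop}\label{realise}
Let $D$ be a diagram from $\bi$ to $\bi'$ which stays to the right of $\tau$. There is a morphism $\tilde D:\cF(\bi^+)\to\cF(\bi'^+)$ of degree $\deg D$ which, under \eqref{embed}, induces the operator of $D$ on $V_\la$ for every $\la\in\Pt$. Moreover $\widetilde{D^*}=\pm\mathbb D\tilde D$.
\end{prop}

\begin{proof}
Move the timetable along $D$, keeping the frozen times fixed. Let $\tilde D$ be the composite of the resulting moves from Section \ref{moves}, with multiplication by $Y_k$ for each dot, and with a suitable overall sign. Crossings of types (b) and (c) are the moves (M2) and (M1). Their formulas and degrees agree. Also $\Gamma$ is unchanged by these crossings, and is symmetric in the two variables of a crossing of type (b).

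The only other step to affect either side occurs when a strand of residue $\kappa_m+d$ passes $\theta_m-d$, for some $0\leq d<h_m$. If $d=0$, its departure passes a single arrival, that of the node $(0,1,m)$. Then (M1) gives rule (d).

Suppose that $d\geq1$. The departure passes $d+1$ arrivals and $d$ frozen departures at residue $\kappa_m+d$. The ensuing arrival passes $d-1$ frozen departures at residue $\kappa_m+d-1$. The total degree is $(d+1)-2d+(d-1)=0$, as required.

Expand this composite as a sum over histories. Each frozen time is passed only once, and by Lemma \ref{bij} it carries its own node at both ends. So the only history is the one in which all nodes follow their strands. If its ends are collision-free then so are all its stages, because the conditions are linear inequalities in the times. Put $u=Y_k(\sT)-\zeta_m-d\hbar$, where $k$ is the moving strand. Up to a sign independent of $\sT$ and $\la$, the history contributes
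\[
u^{d+1}\cdot u^{-d}\cdot1=u\quad\text{(moving right)},\qquad 1\cdot u^{-d}\cdot u^{d-1}=u^{-1}\quad\text{(moving left)}.
\]
On moving right $\Gamma$ loses the factor $u$, and on moving left it gains it. So $\Gamma f$ is unchanged, in agreement with the action of $D$.
\end{proof}

\begin{prop}\label{basis}
Let $\la,\mu\in\Pt$ and $y=x^\la$.
\begin{itemize}
\item[$(i)$] The complex $\cF_\la$ is supported on $\overline{O_y}$ and restricts to $\underline\OO[\ell(y)]$ on $O_y$. Let $v$ be the generator of $\Cb_y(\cF_\la)$.
\item[$(ii)$] The elements $\tilde B_\sT v$, for $\sT\in\SStd(\la,\mu)$, form an $S$-basis of $\Cb_y(\cF_\mu)$. If $\sT$ corresponds to the path $\omega$, then $\deg\sT=\deg\omega$.
\item[$(iii)$] The operators $B_\sT^*:V_\la(\bi_\mu)\to V_\la(\bi_\la)$ are linearly independent.
\end{itemize}
\end{prop}

\begin{proof}
Let $\omega^\la$ be the path in which each node of $\la$ is filled by its own point of $\bi_\la$. In this path, every event of particle $a$ at position $i$ occurs at time $\tau+\xi_a-i+O(\epsilon)$. Hence
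\begin{equation}\label{ground}
\text{if $a<b$, then at each position the events of $a$ in $\omega^\la$ precede those of $b$.}
\end{equation}
(Within a family this holds because $\omega^\la$ is collision-free.) Thus $d^\pm(\omega^\la)=0$. So $X_{\omega^\la}$ is open and dense, and maps isomorphically to $O_y$. No other cell is large enough to map onto $O_y$. This proves $(i)$.

Let $\sT$ correspond to $\omega$. Call two nodes of equal residue an \emph{inversion} of a filling if their entries are in the opposite order to their points in $\bi_\la$. The crossings of type (b) in $B_\sT$ form a reduced word. So the history in which all nodes follow their strands ends at $\sT$, and every other history ends at a filling with fewer inversions. The matrix of values of the $\tilde B_\sT v$ is therefore triangular, and its diagonal entries come from these single histories, which are collision-free throughout by convexity.

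In such a history, any two events change order at most once. Consider events of particles $a<b$ at one position, including frozen events. If $a$ and $b$ lie in one family, they never change order. Otherwise, by \eqref{ground} and Section \ref{moves}, we obtain a factor
\begin{itemize}
\item $\chi_a-\chi_b$ if, in $\omega$, particle $b$ arrives before $a$ departs;
\item $\pm(\chi_a-\chi_b)^{-1}$ if, in $\omega$, particle $b$ departs before $a$ departs;
\item $1$ if, in $\omega$, particle $b$ departs before $a$ arrives.
\end{itemize}
After cancellation, one factor $\pm(\chi_a-\chi_b)$ remains precisely when $b$ is waiting as $a$ departs. Thus
\[
(\tilde B_\sT v)(\omega)=\pm\eu(\omega)=\pm b_\omega(\omega).
\]
Comparing degrees gives $\deg\sT=\deg\omega$. Moreover, the matrices of values of the $\tilde B_\sT v$ and of the basis $\{b_\omega\}$ have the same non-zero determinant, up to sign. The transition matrix has entries in $S$ and determinant $\pm1$, which proves $(ii)$.

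The matrix of the $B_\sT^*$ is triangular for the same reason. Its diagonal entries are non-zero, since only particles from different families pass one another. This proves $(iii)$.
\end{proof}

\subsection{The main theorem}

Put $\cF=\bigoplus_{\mu\in\Pt}\cF_\mu$.

\begin{thm}\label{iso}
Over any field $\Bbbk$, the assignment $D\mapsto\tilde D$ induces an isomorphism of graded algebras
\[
A^\tau\cong\End^\bullet_{\cP_{J,\Bbbk}}(\cF).
\]
\end{thm}

\begin{proof}
Let $E=\End^\bullet_{\cP_J}(\cF)$. Apply (P4) with $\cR_y=\cF_\la$ if $y=x^\la$, and $\cR_y=\cE_y$ otherwise. If $y$ is not dominant, all the resulting morphisms are negligible. If $y$ is dominant, we choose the basis of $C_y(\cF_\mu)\otimes_RS$ to consist of the elements in Proposition \ref{key}$(iii)$, with their negligible lifts, together with the $\tilde B_\sT v$ when $y=x^\la$. This is possible by Lemma \ref{bij} and Proposition \ref{basis}. It follows that $E$ is spanned over $S$ by the elements $\tilde B_\sS\widetilde{B_\sT^*}$ of shapes in $\Pt$.

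By Lemma \ref{descend} and \eqref{embed}, $E$ acts on $V=\bigoplus_{\la,\mu\in\Pt}V_\la(\bi_\mu)$. We claim that the spanning elements act linearly independently. In a non-trivial relation, choose a shape $\la$ which is least dominant among those occurring. An element of shape $\nu$ acts on $V_\la$ through $V_\la(\bi_\nu)$, which is zero unless $\nu\trianglelefteq\la$. So only the terms of shape $\la$ act on $V_\la$. These factor through the line $V_\la(\bi_\la)$, and are independent by Proposition \ref{basis}$(ii)$ and $(iii)$. This proves the claim. Hence the spanning set is an $S$-basis of $E$, and $E$ acts faithfully on $V$.

All entries of a semistandard filling of $\la\in\Pt$ exceed $\tau$, so a diagram which does not stay to the right of $\tau$ acts on $V$ by zero. By Proposition \ref{realise}, $E$ is therefore the $S$-span of the operators of all diagrams. By Lemma \ref{semi}, their images in $E\otimes_S\Bbbk$ satisfy the defining relations of $A$, and $1_\nu$ maps to zero for $\nu\notin\Pt$. We obtain a graded homomorphism $A^\tau\to E\otimes_S\Bbbk$ which sends the cellular basis to a basis.
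\end{proof}

\begin{thm}\label{main}
Let $\Bbbk$ be any field, of characteristic $p\geq0$, and let $e\geq2$, $\theta$ and $\kappa$ be arbitrary. Let $\la,\mu$ be multipartitions of $n$, and choose $\tau$ with $\la,\mu\in\Pt$. If $\la$ and $\mu$ have the same multiset of residues, then the graded decomposition number of $A(n,\theta,\kappa)$ is
\[
d_{\la\mu}(t)={}^pn_{w_\la,w_\mu}(t),
\]
and otherwise it is zero. Moreover, $\Dim1_\mu L(\la)$ is the graded multiplicity of $\cE_{x^\la}$ as a direct summand of $\cF_\mu$.
\end{thm}

\begin{proof}
Suppose that $y$ is dominant and a shift of $\cE_y$ is a summand of $\cF_\mu$. Then $\Cb_y(\cF_\mu)\neq0$ by Lemma \ref{descend}. So $y=x^\nu$ for some $\nu\in\Pt$ with $\SStd(\nu,\mu)\neq\emptyset$. Let $m_{\nu\mu}(t)$ be the graded multiplicity of $\cE_{x^\nu}$ in $\cF_\mu$. It is symmetric in $t$ and $t^{-1}$, it vanishes unless $\nu\trianglerighteq\mu$, and $m_{\nu\nu}=1$.

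The $\cE_{x^\nu}$ remain indecomposable and pairwise non-isomorphic up to shift in $\cP_{J,\Bbbk}$. By Theorem \ref{iso}, each of them determines a simple $A^\tau$-module whose $\mu$-weight space has graded dimension $m_{\nu\mu}(t)$. This module has highest weight $\nu$, in degree zero, so it is $L(\nu)$.

Now take the coefficient of $[x^\la]$ in $\ch\cF_\mu=\sum_\nu m_{\nu\mu}(t)\ch\cE_{x^\nu}$. By \eqref{chE}, Lemmas \ref{char} and \ref{bij}, and Proposition \ref{basis}$(ii)$,
\[
\sum_{\sT\in\SStd(\la,\mu)}t^{\deg\sT}=\sum_{\nu\,:\,x^\nu\in Wx^\la}{}^pn_{w_\la,w_\nu}(t)\,\Dim1_\mu L(\nu).
\]
Comparing with \eqref{dimeq} and using unitriangularity completes the proof.
\end{proof}

Parts $(i)$ and $(ii)$ of the next corollary contain the decomposition formula and the stability theorem of \cite{BCS}; for $(ii)$ see also \cite[Theorem C]{BC}. Part $(iii)$ shows that no smaller class of polynomials would suffice.

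\begin{cor}
Let $\Bbbk$ be any field.
\begin{itemize}
\item[$(i)$] Let $\theta$ be FLOTW and $\kappa$ arbitrary. For one-column multipartitions $\la,\mu$ with the same residues, $d_{\la\mu}(t)={}^ph_{w_\la,w_\mu}(t)$, a polynomial of type $\hat A_{l-1}$.
\item[$(ii)$] For $\la,\mu\in\Pt$, the number $d_{\la\mu}(t)$ is unchanged when a row of length $h_m$ is added to the $m$th components of $\la$ and $\mu$, for all $m$ at once.
\item[$(iii)$] For each finite standard parabolic subgroup of an affine Weyl group of type $A$, every anti-spherical $p$-Kazhdan--Lusztig polynomial is some $d_{\la\mu}(t)$.
\end{itemize}
\end{cor}

\begin{proof}
In $(i)$ we can take every $h_m=1$, so that $J=\emptyset$. In $(ii)$ all coordinates of $x^\la$ and $x^\mu$ drop by $1$, so $w_\la$ and $w_\mu$ are unchanged. In $(iii)$ we may rotate the Dynkin diagram so that $W_J=\mathfrak S_{h_1}\times\dots\times\mathfrak S_{h_l}$. Take $e\geq N$, $\tau=0$, $\theta_m=h_m-1+m/(l+1)$ and $\kappa_m=1-h_m$. Given minimal coset representatives $v,w$, choose a strictly increasing integral point $x^+$ with $x^+_1,\dots,x^+_N$ sufficiently negative. Then $vx^+=x^\la$ and $wx^+=x^\mu$ for some $\la$ and $\mu$.
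\end{proof}

\subsection{Level--rank duality}

We now assume that $l\geq2$. For a charge $\mathbf s\in\ZZ^l$ we take $\kappa_m=s_m$ modulo $e$ and $\theta_m=m/(l+1)-s_m$. The \emph{abacus} of $\la$ is the set of beads
\[
\big(m,\ s_m+c-1-(\text{length of column $c$ of }\la^{(m)})\big)\qquad(1\leq m\leq l,\ c\geq1).
\]
Pairs $(\la,\mathbf s)$ correspond bijectively to subsets of $\{1,\dots,l\}\times\ZZ$ which contain $(m,j)$ for all $j\gg0$ and for no $j\ll0$. The map
\[
(m,\ i-1+eq)\longmapsto(e+1-i,\ l-m+lq)\qquad(1\leq i\leq e,\ q\in\ZZ)
\]
therefore turns $(\la,\mathbf s)$ into a pair $(\la^*,\mathbf s^*)$ of level $e$, which we consider in quantum characteristic $l$. Applying the construction twice gives the identity. By a \emph{class} we mean the set of all multipartitions with a given charge and a given multiset of residues. A class $\Lambda$ determines a direct factor $A_\Lambda$ of the corresponding algebra.

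\begin{lem}\label{abacus}
If $\Lambda$ is a class, then so is $\Lambda^*$. For suitable starting times, both are described by the same group $W$, and there is a diagram automorphism $\iota$ of $W$ with the following property. If $(J,K)$ are the parabolic types for $\Lambda$, then $(\iota K,\iota J)$ are those for $\Lambda^*$, and $w\mapsto\iota(w^{-1})$ carries the double coset of $w_\la$ to that of $w_{\la^*}$. Moreover, the points $x^\la$, $\la\in\Lambda$, form a lower ideal among the dominant points of their orbit.
\end{lem}

\begin{proof}
Take $Q\gg0$, and use $\tau=1-eQ$ for $\Lambda$ and $\tau=1-lQ$ on the dual side. On both sides the particles are the beads with $q<Q$, and their positions are obtained by replacing $q$ with $q-Q+1$. The $x^\la$ are then the dominant points of one orbit which satisfy $x_a<e$ for $1\leq a\leq N$. This says that $\langle v_a\mid x_a\geq e\rangle\subseteq\langle v_a\mid a>N\rangle$. The condition is closed and $I$-stable, which proves the last statement.

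Number the families by the weakly increasing function $\beta$ with $\beta_{(c,m)}=m-1$ and $\beta_{a+N}=\beta_a+l$. The abacus is recorded by the set of pairs $(\beta_a,x^\la_a)$, that is, by the pairs $(\beta_{w_\la(a)},x^+_a)$ for $a\in\ZZ$. Directly from the definition, the corresponding set for $\la^*$ is its image under $(\beta,x)\mapsto(e-1-x,\,l-1-\beta)$.

Choose a reflection $\rho(a)=a_0-a$ of $\ZZ$ such that $0\leq x^+_{\rho(a)}<e$ exactly when $1\leq a\leq N$. The dual families are then numbered by $e-1-x^+_{\rho(a)}$, and the dual weakly increasing point is $l-1-\beta_{\rho(a)}$. Neither depends on $\la\in\Lambda$. So $\Lambda^*$ lies in a class, and by symmetry it is one. The dual double coset is that of $\rho w_\la^{-1}\rho$, so we take $\iota$ to be conjugation by $\rho$.
\end{proof}

We recall the results on Koszul duality that we need. For any $J,K$ of finite type, let $\cD^K_J$ be the bounded homotopy category of $\cP_{J,\Bbbk}$ on $\Fl_K$, with morphisms of degree zero. Here we kill the $\cE_z$ with $sz\leq z$ for some $s\in J$, and we omit empty indices. Write $\{1\}$ for the shift of sheaves, $[1]$ for the shift of complexes, and $(1)=\{-1\}[1]$ for the \emph{twist}. Orbits are now labelled by minimal coset representatives. Let $\pi:\Fl_\emptyset\to\Fl_J$ be the projection, let $w_J$ be the longest element of $W_J$, and put $d=\ell(w_J)$. We write $\mathsf q$ for the quotient functors $\cD\to\cD_K$ and $\cD^J\to\cD^J_K$.

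\begin{itemize}
\item[(K1)] (\cite{AR}.) The category $\cD^J$ has a perverse t-structure, stable under twists, whose heart contains standard and costandard objects $\Delta^J_v$ and $\nabla^J_v$. Both agree with $\cE_v$ modulo objects of smaller support. A parity complex is an iterated extension of objects $\Delta^J_v\{a\}$, counted by its stalks, and of objects $\nabla^J_v\{a\}$, counted by its costalks. The functor $\pi^*\{d\}$ is t-exact. For $u\in W_J$ we have
\[
\pi_*\Delta_{vu}\cong\Delta_v^J\{-\ell(u)\},\qquad\pi_*\nabla_{vu}\cong\nabla^J_v\{\ell(u)\},
\]
and $\pi^*\Delta^J_v$ is an iterated extension of the $\Delta_{vu}\{-\ell(u)\}$.
\item[(K2)] (\cite[Section 6]{AMRW}, where $\cD_K$ appears as a category of Whittaker sheaves; see \cite[Part 3]{RW}.) Let $p$ be odd and let $\Bbbk$ be a sufficiently large finite field. Then $\cD_K$ has a t-structure for which $\mathsf q$ is exact. For $u\in W_K$ and $v,v'$ minimal in $W_Kv$, $W_Kv'$, we have $\mathsf q\Delta_{uv}\cong\mathsf q\Delta_v(-\ell(u))$ and $\mathsf q\nabla_{uv}\cong\mathsf q\nabla_v(\ell(u))$. The space $\Hom(\mathsf q\Delta_v,\mathsf q\nabla_{v'}(a)[i])$ is $\Bbbk$ if $v=v'$ and $a=i=0$, and is zero otherwise. There is an equivalence $\varkappa:\cD^K\to\cD_K$ with $\varkappa\circ\{1\}\cong(1)\circ\varkappa$ which sends $\Delta^K_{v^{-1}}$ to $\mathsf q\Delta_v$ and $\nabla^K_{v^{-1}}$ to $\mathsf q\nabla_v$.
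\end{itemize}

The duality in (K2) allows a parabolic subgroup on one side only, and we need one on each side. To obtain this we push forward tilting objects, an idea which goes back to \cite{BBM}.

\begin{thm}\label{duality}
Let $\Bbbk$ be algebraically closed of odd characteristic, let $l,e\geq2$, and let $\Lambda$ be a class. There is a triangulated equivalence
\[
\Psi:D^b(A_\Lambda\text{-}\mathrm{gmod})\longrightarrow D^b(A_{\Lambda^*}\text{-}\mathrm{gmod})
\]
such that $\Psi\circ\langle1\rangle\cong\langle-1\rangle[-1]\circ\Psi$ and $\Psi(\Delta(\la))\cong\Delta(\la^*)$ for all $\la\in\Lambda$. In particular,
\[
\Ext^i(\Delta(\la),\Delta(\mu)\langle j\rangle)\cong\Ext^{i-j}(\Delta(\la^*),\Delta(\mu^*)\langle-j\rangle).
\]
\end{thm}

\begin{proof}
We shall construct a tilting complex. This commutes with field extension, so we may take $\Bbbk$ as in (K2). The functors $\pi_*$ and $\pi^*$ preserve $P_s$-equivariance, and hence preserve negligible morphisms. So they descend to functors between $\cD_K$ and $\cD_K^J$, where $\pi_*$ has left adjoint $\pi^*$ and right adjoint $\pi^*\{2d\}$. Put
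\[
\Phi=\pi_*\varkappa:\cD^K\longrightarrow\cD_K^J.
\]

\emph{Step 1: standard objects.} Let $\Omega$ be the set of $v$ which are minimal in $W_KvW_J$ and satisfy $v^{-1}W_Kv\cap W_J=1$. These label the parity sheaves which survive in $\cD^J_K$. For $v\in\Omega$ put $\Delta'_v=\mathsf q\Delta^J_v$ and $\nabla'_v=\mathsf q\nabla^J_v$.

If $v$ is minimal in its double coset but not in $\Omega$, then $vs=s'v$ for some $s\in J$ and $s'\in K$. Computing $\pi_*\mathsf q\Delta_{vs}$ in two ways shows that $X=\mathsf q\Delta_v^J$ satisfies $X\{-1\}\cong X(-1)$. As $X$ is a bounded complex, $X=0$. Similarly $\mathsf q\nabla^J_v=0$. Thus $\pi_*$ kills the standard and costandard objects of $\cD_K$ in such double cosets, while for $v\in\Omega$ and $u\in W_J$
\begin{equation}\label{push}
\pi_*\mathsf q\Delta_{vu}\cong\Delta'_v(\ell(u))[-\ell(u)],\qquad\pi_*\mathsf q\nabla_{vu}\cong\nabla'_v(-\ell(u))[\ell(u)].
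\end{equation}
For $v\in\Omega$, each $vu$ is minimal in $W_Kvu$. Adjunction, (K1) and (K2) therefore give
\begin{equation}\label{orth}
\Hom(\Delta'_v,\nabla'_{v'}(a)[i])=\begin{cases}\Bbbk&\text{if }v=v'\text{ and }a=i=0,\\0&\text{otherwise.}\end{cases}
\end{equation}
So the $\Delta'_v$ and $\nabla'_v$ are dual full exceptional collections. Writing $\Delta'_v=\pi_*\mathsf q\Delta_{vw_J}\{d\}$, we also find that
\[
\Hom(\Delta'_v,\Delta'_{v'}(a)[i])=\Hom(\mathsf q\Delta_{vw_J},\ \mathsf q\pi^*\Delta^J_{v'}\{d\}(a)[i]).
\]
This vanishes for $i<0$, since both objects are perverse before the shift $[i]$. Dually, there are no negative extensions between twists of the $\nabla'_v$.

\emph{Step 2: $\Phi$ sends parity complexes to tilting objects.} Let $\cE$ be a self-dual parity complex on $\Fl_K$. By (K1) and (K2), $\varkappa\cE$ is an iterated extension of twists of standard objects, and also of twists of costandard objects. By \eqref{push}, $\Phi\cE$ is an iterated extension of objects $\Delta'_v(a)[-j]$ with $j\geq0$, and also of objects $\nabla'_v(a)[j]$ with $j\geq0$. The first description shows that $\Hom(\Phi\cE,\nabla'_v(a)[i])=0$ for $i>0$, and the second shows this for $i<0$. Dually, $\Hom(\Delta'_v,\Phi\cE(a)[i])=0$ for $i\neq0$.

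Hence $\Phi\cE$ is an iterated extension of twists of the $\Delta'_v$, and also of twists of the $\nabla'_v$. By \eqref{push} and an Euler characteristic count, the number of terms labelled by $v$ in either case is the coefficient of $[v^{-1}x^+]$ in $\ch\cE$, evaluated at $t=1$. In particular $\Phi$ kills $\cE_z$ when $z$ is not dominant, and so factors through $\cP_{J,\Bbbk}$.

\emph{Step 3: morphisms.} Let $X$ be a twist of a standard object of $\cD_K$, and $X'$ a twist of a costandard object. Then $\Hom(X,X'[1])=0$. The map $\Hom(X,X')\to\Hom(\pi_*X,\pi_*X')$ is onto: by \eqref{push} and \eqref{orth}, the target is zero unless it is spanned by a twist of the canonical map $\Delta'_v\to\nabla'_v$. By the four lemma, surjectivity passes to iterated extensions in each variable.

Put $\cF_\Lambda=\bigoplus_{\mu\in\Lambda}\cF_\mu$. By Theorem \ref{iso} we obtain a surjective homomorphism
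\[
A_\Lambda\longrightarrow\bigoplus_a\Hom(\Phi\cF_\Lambda,\Phi\cF_\Lambda(a)).
\]
By Step 2, \eqref{orth} and Lemmas \ref{char} and \ref{bij}, the target has dimension $\sum_{\la\in\Lambda}(\sum_\mu|\SStd(\la,\mu)|)^2=\dim A_\Lambda$. So the map is an isomorphism. Step 2 also gives $\Hom(\Phi\cF_\Lambda,\Phi\cF_\Lambda(a)[i])=0$ for $i\neq0$.

\emph{Step 4: the equivalence.} For $\la\in\Lambda$ let $v_\la\in\Omega$ satisfy $x^\la=v_\la^{-1}x^+$. By Lemma \ref{abacus} the $v_\la$ form a lower ideal of $\Omega$. By that lemma and Theorem \ref{iso}, the subcategory of $\cD_K^J$ generated by the shifts of the $\cE_{v_\la}$ is $D^b(A_{\Lambda^*}\text{-}\mathrm{gmod})$. Here we use $*$ to identify left and right modules; then $\cE_{v_\la}$ becomes the projective module $P(\la^*)$, and $\{1\}$ becomes $\langle-1\rangle$.

The object $\Phi\cE_{x^\la}$ agrees with $\cE_{v_\la}$ modulo the subcategory generated by the shifts of the $\cE_v$ with $v<v_\la$. So the summands of the twists of $\Phi\cF_\Lambda$ generate $D^b(A_{\Lambda^*}\text{-}\mathrm{gmod})$. By Step 3 and tilting theory \cite{Kel}, there is an equivalence $\Psi$ which sends $P(\la)$ to $\Phi\cE_{x^\la}$ and intertwines $\langle-1\rangle$ with $(1)=\langle1\rangle[1]$.

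Finally, $\SStd(\nu,\la)\neq\emptyset$ implies $x^\nu\leq x^\la$, by Lemma \ref{bij} and Proposition \ref{basis}$(i)$. Let $\mathcal C$ be the subcategory generated by the shifts of the $P(\nu)$ with $x^\nu<x^\la$. It follows that $\Delta(\la)$ is the unique object which is right orthogonal to $\mathcal C$ and isomorphic to $P(\la)$ modulo $\mathcal C$. The same description applies to $\Delta(\la^*)$, and $\Psi$ respects it. Hence $\Psi(\Delta(\la))\cong\Delta(\la^*)$.
\end{proof}

\begin{thebibliography}{AMRW}

\bibitem[ACR]{ACR} P.~Achar, N.~Cooney and S.~Riche, \emph{The parabolic exotic t-structure}, \'Epijournal G\'eom. Alg\'ebrique \textbf{2} (2018).

\bibitem[AMRW]{AMRW} P.~Achar, S.~Makisumi, S.~Riche and G.~Williamson, \emph{Koszul duality for Kac--Moody groups and characters of tilting modules}, J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem[AR]{AR} P.~Achar and S.~Riche, \emph{Modular perverse sheaves on flag varieties, II: Koszul duality and formality}, Duke Math. J. \textbf{165} (2016).

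\bibitem[BBM]{BBM} A.~Beilinson, R.~Bezrukavnikov and I.~Mirkovi\'c, \emph{Tilting exercises}, Mosc. Math. J. \textbf{4} (2004).

\bibitem[Bow]{Bow} C.~Bowman, \emph{The many integral graded cellular bases of Hecke algebras of complex reflection groups}, Amer. J. Math. \textbf{144} (2022).

\bibitem[BC]{BC} C.~Bowman and A.~Cox, \emph{Modular decomposition numbers of cyclotomic Hecke and diagrammatic Cherednik algebras: a path theoretic approach}, Forum Math. Sigma \textbf{6} (2018).

\bibitem[BCH]{BCH} C.~Bowman, A.~Cox and A.~Hazi, \emph{Path isomorphisms between quiver Hecke and diagrammatic Bott--Samelson endomorphism algebras}, Adv. Math. \textbf{429} (2023).

\bibitem[BCS]{BCS} C.~Bowman, A.~Cox and L.~Speyer, \emph{On graded decomposition numbers for rational Cherednik algebras}, arXiv preprint (2015); published as \emph{A family of graded decomposition numbers for diagrammatic Cherednik algebras}, Int. Math. Res. Not. (2017), 2686--2734.

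\bibitem[EL]{EL} B.~Elias and I.~Losev, \emph{Modular representation theory in type A via Soergel bimodules}, arXiv:1701.00560.

\bibitem[GV]{GV} I.~Gessel and G.~Viennot, \emph{Binomial determinants, paths, and hook length formulae}, Adv. Math. \textbf{58} (1985).

\bibitem[HM]{HM} J.~Hu and A.~Mathas, \emph{Seminormal forms and cyclotomic quiver Hecke algebras of type A}, Math. Ann. \textbf{364} (2016).

\bibitem[JMW]{JMW} D.~Juteau, C.~Mautner and G.~Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem[Kel]{Kel} B.~Keller, \emph{Deriving DG categories}, Ann. Sci. \'Ecole Norm. Sup. \textbf{27} (1994).

\bibitem[LW]{LW} N.~Libedinsky and G.~Williamson, \emph{The anti-spherical category}, Adv. Math. \textbf{405} (2022).

\bibitem[Los]{Los} I.~Losev, \emph{Proof of Varagnolo--Vasserot conjecture on cyclotomic categories $\mathcal O$}, Selecta Math. \textbf{22} (2016).

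\bibitem[Lus]{Lus} G.~Lusztig, \emph{Canonical bases arising from quantized enveloping algebras}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[MR]{MR} C.~Mautner and S.~Riche, \emph{Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirkovi\'c--Vilonen conjecture}, J. Eur. Math. Soc. \textbf{20} (2018).

\bibitem[RW]{RW} S.~Riche and G.~Williamson, \emph{Tilting modules and the $p$-canonical basis}, Ast\'erisque \textbf{397} (2018).

\bibitem[RSVV]{RSVV} R.~Rouquier, P.~Shan, M.~Varagnolo and E.~Vasserot, \emph{Categorifications and cyclotomic rational double affine Hecke algebras}, Invent. Math. \textbf{204} (2016).

\bibitem[SVV]{SVV} P.~Shan, M.~Varagnolo and E.~Vasserot, \emph{Koszul duality of affine Kac--Moody algebras and cyclotomic rational double affine Hecke algebras}, Adv. Math. \textbf{262} (2014).

\bibitem[Ugl]{Ugl} D.~Uglov, \emph{Canonical bases of higher-level $q$-deformed Fock spaces and Kazhdan--Lusztig polynomials}, in: Physical Combinatorics, Progr. Math. \textbf{191}, Birkh\"auser, 2000.

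\bibitem[VV]{VV} M.~Varagnolo and E.~Vasserot, \emph{Canonical bases and KLR-algebras}, J. Reine Angew. Math. \textbf{659} (2011).

\bibitem[Web1]{Web} B.~Webster, \emph{Rouquier's conjecture and diagrammatic algebra}, Forum Math. Sigma \textbf{5} (2017).

\bibitem[Web2]{Web2} B.~Webster, \emph{Weighted Khovanov--Lauda--Rouquier algebras}, Doc. Math. \textbf{24} (2019).

\end{thebibliography}

\end{document}
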